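\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,url}

\newcommand{\Aff}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\Zbar}{{\overline{\Z}}}
\newcommand{\Ebar}{{\overline{E}}}
\newcommand{\Fbar}{{\overline{F}}}
\newcommand{\Kbar}{{\overline{K}}}
\newcommand{\Lbar}{{\overline{L}}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\calY}{{\mathcal Y}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\LL}{{\mathbf L}}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Trop}{Trop}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
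\newtheorem{proposition}[theorem]{Proposition}

\usepackage{hyperref}
\usepackage[alphabetic,lite]{amsrefs}

\begin{document}

\title[Totally $p$-adic integers]{Decidability of the ring of totally $p$-adic algebraic integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the ring of all totally $p$-adic algebraic integers has a decidable first-order theory, and that the same holds for the ring of all totally real algebraic integers once a prime is inverted. More generally, for every algebraic extension $L$ of the field of totally $p$-adic numbers, the theory of the ring of integers of $L$ is Turing equivalent to the theory of $L$ with a predicate for integrality above $p$. In none of these rings is $\Z$ definable.
\end{abstract}

\maketitle

\section{Introduction}\label{S:introduction}

\subsection{Background}
An algebraic number is \emph{totally real} if its minimal polynomial splits over $\R$, and \emph{totally $p$-adic} if it splits over $\Q_p$. Write $\Q^{\mathrm{tr}}$ and $\Q^{\mathrm{t}p}$ for the fields of such numbers, and $\Z^{\mathrm{tr}}$ and $\Z^{\mathrm{t}p}$ for their rings of integers. Both fields are decidable, by theorems of M.~Fried, D.~Haran and H.~V\"olklein~\cite{FHV} and of Yu.~Ershov~\cite{Ershov1996}. But J.~Robinson~\cite{Robinson1962} proved that $\Z$ is definable in $\Z^{\mathrm{tr}}$, so this ring is undecidable. The decision problem for $\Z^{\mathrm{t}p}$ is listed as open in the survey of J.~Koenigsmann~\cite{Koenigsmann}*{\S5.3}.

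Most known results on rings of integers $\OO_L$ of algebraic extensions $L$ of $\Q$ are negative. B.~Mazur, K.~Rubin and A.~Shlapentokh showed that $\Z$ is definable in $\OO_L$ whenever some positive integer divides the degree of no number field inside $L$ \cite{MRS1}, and that $\OO_L$ is undecidable whenever $L$ is abelian over $\Q$ \cite{MRS2}.

The positive results rest on local-global principles for integral points. L.~van den Dries~\cite{vdD} used that of R.~Rumely to prove that the ring $\Zbar$ of all algebraic integers is decidable; see also~\cite{vdDM}. A.~Prestel and J.~Schmid~\cite{PS} treated $\Zbar\cap\R$ and $\Zbar\cap\Q_p$, and L.~Darni\`ere~\cite{Darniere2001} treated rings whose fraction field is pseudo algebraically closed. The principle appropriate to $\Z^{\mathrm{t}p}$ is due to L.~Moret-Bailly~\cite{MB}; see also~\cite{GPR}. It gives a criterion for solvability of equations, so the difficulty lies in sentences with alternating quantifiers. General classes of Pr\"ufer domains satisfying such principles were studied by Darni\`ere~\cite{Darniere2000} and Ershov~\cite{Ershov2001}; this is the earlier work closest to ours.

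\subsection{Our results}
The following notation is fixed throughout. Let $K\subset\Qbar$ be a number field and $S$ a finite set of places of $K$, none of them complex. Let $K^S$ be the largest algebraic extension of $K$ in which all places of $S$ split completely. Let $T$ be a finite set of places of $K$ containing the archimedean ones, and assume that
\[
T\not\subseteq S.
\]
Let $L$ be any field with $K^S\subseteq L\subseteq\Qbar$, and let $\OO_{L,T}$ be the ring of elements of $L$ that are integral at every place not above $T$.

\begin{theorem}\label{T:decidable}
The ring $\OO_{K^S,T}$ is decidable. In particular, $\Z^{\mathrm{t}p}$ and $\Z^{\mathrm{tr}}[1/p]$ are decidable for every prime $p$.
\end{theorem}

This follows from a reduction valid for every $L$, with no hypothesis on its completions or its absolute Galois group. For each finite $\pp\in S$, let $R_\pp$ be the ring of elements of $L$ integral at all places above $\pp$. Let $\LL$ be the field $L$ expanded by predicates for the $R_\pp$.

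\begin{theorem}\label{T:reduction}
The theory of $\OO_{L,T}$ is Turing reducible to the theory of $\LL$. If $S\cap T$ contains no finite place, the two theories are Turing equivalent.
\end{theorem}

For example, if $L\supseteq\Q^{\mathrm{tr}}$, then $\OO_L[1/p]$ is decidable if and only if the field $L$ is.

\begin{theorem}\label{T:undefinable}
No infinite subset of a number field is definable in $\OO_{L,T}$, even with parameters. In particular, $\Z$ is not definable in $\OO_L$ if $L\supseteq\Q^{\mathrm{t}p}$ for some prime $p$.
\end{theorem}

Robinson's theorem shows that all three statements fail for $K=\Q$ and $S=T=\{\infty\}$. So the assumption $T\not\subseteq S$ cannot be dropped.

We prove that conditions definable in $\LL$ are independent of conditions on divisors away from $S\cup T$. Section~\ref{S:local-global} constructs points with prescribed divisors. Section~\ref{S:definable sets} shows that such points can be found inside sets definable in $\LL$. Sections \ref{S:divisors} and~\ref{S:axioms} turn this into a complete set of axioms, in the manner of the interpolative fusions of~\cite{KTW}. In Section~\ref{S:quaternion} we remove the predicates $R_\pp$ for $L=K^S$, using B.~Poonen's description of integrality by traces of quaternions of norm~$1$ \cite{Poonen}.

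All our languages contain a constant for an algebraic integer generating $K$. Its type is isolated, so this does not change the Turing degree of any of the theories.

\section{A local-global principle}\label{S:local-global}

For a place $v$ of $L$, let $L_v$ be the union of the completions at $v$ of the number fields in $L$. Let $\calS$ be the set of non-complex places of $L$ above $S$. For $v\in\calS$, let $|\cdot|_v$ extend a fixed absolute value for the place of $K$ below $v$. Put
\[
B=\{x\in L : |x|_v\le1\text{ for all }v\in\calS\}.
\]
By weak approximation, a real place of $K$ outside $S$ becomes complex in some quadratic subextension of $K^S$. Thus $\calS$ contains all real places of $L$. An element that is nonnegative at all of these is totally nonnegative in some number field inside $L$, and so is a sum of four squares. Hence $B$ is definable in $\LL$: it consists of the $x$ that lie in every $R_\pp$ and for which $1-x^2$ is a sum of four squares.

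Let $P$ be the set of places of $K$ outside $S\cup T$. Let $X$ be the set of places of $L$ above $P$, viewed as valuations $v\colon L^\times\to\Q$ with $v(K^\times)=\Z$. Let $\Gamma$ be the group of functions $X\to\Q$ that factor through the places of some number field in $L$ and vanish above all but finitely many elements of $P$. We order $\Gamma$ pointwise. For $a\in L^\times$, let $\dv a\in\Gamma$ be the function $v\mapsto v(a)$. Set $\dv 0=0$, and apply $\dv$ to tuples coordinatewise.

\begin{theorem}[{\cite{MB}*{Th\'eor\`eme~1.3}}]\label{T:MB}
Let $\Sigma_0$ be a finite set of places of $K$ containing the archimedean ones, let $A$ be the ring of $\Sigma_0$-integers of $K$, and let $\Sigma\subsetneq\Sigma_0$. Let $\calY\to\Spec A$ be smooth, affine and surjective, with geometrically integral generic fiber $Y$. For each $v\in\Sigma$, let $K'_v$ be a finite Galois extension of $K_v$, and let $\Omega_v\subseteq Y(K'_v)$ be nonempty, open and stable under $\Gal(K'_v/K_v)$. Then there are a finite extension $K'$ of $K$ and a point $y$ of $\calY$ over the integral closure of $A$ in $K'$ such that, for each $v\in\Sigma$, every $K$-embedding $K'\to\Kbar_v$ has image in $K'_v$ and sends $y$ into $\Omega_v$.
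\end{theorem}

\begin{proposition}\label{P:local-global}
Let $W$ be a smooth geometrically integral affine $L$-variety. Let $c\colon W\to\Aff^m$ and $\phi\colon W\to\G_{\mathrm m}^r$ be morphisms, where $m,r\ge0$, and let $\gamma\in\Gamma^r$. Suppose that
\begin{enumerate}
\item[(i)] for each $v\in\calS$, some $w_v\in W(L_v)$ satisfies $|c_k(w_v)|_v<1$ for all $k$; and
\item[(ii)] for each $v\in X$, some $w_v\in W(\Lbar_v)$ satisfies $v(\phi(w_v))=\gamma(v)$.
\end{enumerate}
Then there exists $w\in W(L)$ with $c(w)\in B^m$ and $\dv\phi(w)=\gamma$. If $\phi_1$ is nonconstant, we may also require $\phi_1(w)$ to lie outside a given number field.
\end{proposition}

\begin{proof}
Choose a number field $M$ with $K\subseteq M\subseteq L$ such that $W$, $c$ and $\phi$ are defined over $M$ and $\gamma$ factors through the places of $M$. Let $u$ be a place of $M$ above $S$. If $u$ is complex, put $\Omega_u=W(M_u)$. Otherwise let $\Omega_u\subseteq W(M_u)$ be the open set on which all $|c_k|_u<1$.

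After enlarging $M$, we may assume that every $\Omega_u$ is nonempty. If not, each field in a tower exhausting $L$ would have a place with $\Omega_u=\emptyset$. This property passes to restrictions, so K\"onig's lemma would give a place in $\calS$ violating~(i).

Let $Y=\Res_{M/K}W$, which is smooth, affine and geometrically integral. For $v\in S$, take $K'_v=K_v$ and $\Omega_v=\prod_{u\mid v}\Omega_u$. Choose a nonempty finite set $P_0\subset P$, and let $A$ and $A_M$ be the rings of $(S\cup T\cup P_0)$-integers of $K$ and $M$. If $P_0$ is large enough, then $\gamma$ is supported above $P_0$, and $Y$ has a smooth affine surjective model $\calY$ over $A$ on which $\Res_{M/K}\phi$ extends to a morphism to $\Res_{A_M/A}\G_{\mathrm m}^r$.

For $\qq\in P_0$ we have $Y(\Kbar_\qq)=\prod_\tau W^\tau(\Kbar_\qq)$, where $\tau$ runs over the $K$-embeddings $M\to\Kbar_\qq$. Consider the points $(w_\tau)$ with
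\[
v_\qq(\phi^\tau(w_\tau))=\gamma(v_\qq\circ\tau)\qquad\text{for all }\tau.
\]
They form an open Galois-stable set, which is nonempty by~(ii). Choose a finite Galois extension $K'_\qq$ of $K_\qq$ over which this set has a point, and let $\Omega_\qq$ be its set of $K'_\qq$-points.

Since $T\not\subseteq S$, Theorem~\ref{T:MB} applies with $\Sigma=S\cup P_0$. It gives $y\in Y(K')=W(M\otimes_KK')$ with $K'\subseteq K^S\subseteq L$. Let $w$ be the image of $y$ under $M\otimes_KK'\to L$. Every place of $L$ is induced by a $K$-embedding $\rho$ of $L$ in the algebraic closure of a completion of $K$, and $\rho(w)$ is the component of $\rho(y)$ indexed by $\rho|_M$. So $c(w)\in B^m$, and $\dv\phi(w)$ agrees with $\gamma$ above $P_0$. Above $P-P_0$ both vanish.

For the last statement, enlarge $M$ at the outset so that it contains the intersection of $L$ with the given number field. For one $\qq\in P_0$, require in addition that $\phi_1^\tau(w_\tau)\notin\tau(M)K_\qq$ for all $\tau$. This condition is open and Galois-stable. It leaves the set nonempty, since $\tau(M)K_\qq$ has empty interior in $\Kbar_\qq$, while the image under $\phi_1^\tau$ of a nonempty open set has nonempty interior.
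\end{proof}

\section{Definable sets in the fraction field}\label{S:definable sets}

The goal of this section is the following statement. A subfield is called \emph{closed} if it is countable and relatively algebraically closed.

\begin{proposition}\label{P:open}
Let $F$ be a model of the theory of $\LL$, and let $E\subseteq F$ be a closed subfield. Let $x\in(F^\times)^r$ satisfy a formula $\delta$ with parameters in $E$, and let $V\subseteq\G_{\mathrm m}^r$ be the locus of $x$ over $E$. Then there exist a smooth geometrically integral affine $F$-variety $W$, a dominant morphism $\phi\colon W\to V_F$, and a morphism $c\colon W\to\Aff^m$ vanishing at some point of $W(F)$, such that $\delta(\phi(w))$ holds for all $w\in W(F)$ with $c(w)\in B(F)^m$.
\end{proposition}

The conclusion is a disjunction, over the complexity of $(W,\phi,c)$, of first-order statements about finitely many elements of $E$. So we may replace $F$ by any model realizing the type of $(E,x)$. Thus for the rest of this section we take $F=L^{\N}/\calU$, where $\calU$ is a nonprincipal ultrafilter on $\N$.

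For a sequence $v=(v_i)$ in $\calS$, let $F_v=\prod_i L_{v_i}/\calU\supseteq F$, and let $\Fbar_v$ be its algebraic closure in $\prod_i\Lbar_{v_i}/\calU$. This field has an absolute value with values in $\R^{\N}/\calU$. The elements whose absolute value is bounded by an integer form a valuation ring containing $K$. We write $v$ also for the associated valuation, whose residue characteristic is $0$. The group $G_v=\Gal(\Fbar_v/F_v)$ preserves $v$, since conjugates over $L_{v_i}$ have equal absolute values.

Call an embedding $j$ of a subfield $N\subseteq\Fbar_v$ into $\Fbar_v$ \emph{small} if
\[
v(j(a)-a)>v(a)\qquad\text{for all }a\in N^\times.
\]
The next lemma is a variant of the usual embedding arguments of Ax--Kochen and Ershov.

\begin{lemma}\label{L:small}
Let $j\colon N\to\Fbar_v$ be a small embedding.
\begin{enumerate}
\item[(i)] It extends uniquely to a small embedding of the algebraic closure $\overline N$.
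\item[(ii)] Suppose that $N$ is countable, algebraically closed and $G_v$-stable, and that $j$ commutes with $G_v$. Let $x\in F_v$. Then $j$ extends to a small embedding of $\overline{N(x)}$ commuting with $G_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Two extensions differ by a small automorphism $\tau$ of $\overline N$ over $N$. Distinct roots of unity have distinct residues, so $\tau$ fixes all roots of unity. If $\tau$ had order $n>1$ on a finite Galois extension $N_1$ of $N$, it would have an eigenvector in $N_1(\mu_n)$ with eigenvalue in $\mu_n-\{1\}$, contrary to smallness. This proves uniqueness.

For existence, Zorn's lemma lets us assume that $j$ has no small extension to a larger subfield of $\overline N$. Since $j$ preserves $v$, it extends to a valuation-preserving embedding of the henselization of $N$. This extension is small, because each nonzero element of the henselization has the form $b(1+\epsilon)$ with $b\in N$ and $v(\epsilon)>0$. So $N$ is henselian.

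Suppose that an element $\xi$ of the residue field of $\Fbar_v$ has finite degree $d>1$ over the residue field of $N$. Lift its minimal polynomial to a monic polynomial $q$ over $N$. Then $q$ and $j(q)$ have the same reduction, so they have roots $\alpha$ and $\alpha'$ with residue $\xi$. Since $v(\sum_{i<d}b_i\alpha^i)=\min_i v(b_i)$ for $b_i\in N$, the extension of $j$ sending $\alpha$ to $\alpha'$ is small, a contradiction.

Suppose that $b\in N^\times$ and $v(b)\notin\ell\, v(N^\times)$ for a prime $\ell$. Choose $\ell$th roots $\alpha$ of $b$ and $\alpha'$ of $j(b)$ such that $\alpha'/\alpha$ has residue $1$. The nonzero terms of a sum $\sum_{i<\ell}b_i\alpha^i$ have distinct valuations, so again $\alpha\mapsto\alpha'$ gives a small extension, a contradiction.

Thus $N$ is henselian, with divisible value group and algebraically closed residue field of characteristic $0$. Hence $N=\overline N$.

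(ii) We may assume that $x\notin N$. For $a\in N$, consider the ball
\[
D_a=\{y\in\Fbar_v : v\bigl((y-j(a))-(x-a)\bigr)>v(x-a)\}.
\]
Suppose that $a\ne b$ and $v(x-a)\le v(x-b)$. The centers of $D_a$ and $D_b$ differ by $j(a-b)-(a-b)$, whose valuation exceeds $v(a-b)\ge v(x-a)$. So $D_b\subseteq D_a$. In particular the balls are nested, and $\sigma D_a=D_{\sigma a}=D_a$ for $\sigma\in G_v$. The average of the conjugates of the center of $D_a$ therefore lies in $D_a\cap F_v$.

Membership in $D_a$ amounts to the countably many inequalities $n\,|(y-j(a))-(x-a)|<|x-a|$ for $n\in\N$. By $\aleph_1$-saturation of the ultraproduct, some $x'\in F_v$ lies in every $D_a$. Then $x'\notin j(N)$, so $j$ extends to $N(x)$ by $x\mapsto x'$. This extension commutes with $G_v$, and it is small because $N(x)^\times$ is generated by $N^\times$ and the elements $x-a$. Let $j'$ be its small extension to $\overline{N(x)}$. For $\sigma\in G_v$, the map $\sigma^{-1}j'\sigma$ is another one, so it equals $j'$ by~(i).
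\end{proof}

Let $G=\Gal(\Fbar/F)$. For a closed subfield $E\subseteq F$, let $\Ebar$ be its algebraic closure in $\Fbar$. Call a $K$-embedding $j\colon\Ebar\to\Fbar$ \emph{admissible} if it commutes with $G$ and is small with respect to every $v\in\calS^{\N}$ and every $F$-embedding $\Fbar\to\Fbar_v$.

Let $j$ be admissible on $\Ebar$, and let $E'\supseteq E$ be another closed subfield. We describe admissible extensions of $j$ to $\overline{E'}$ by points on varieties, using the twisting (or ``field crossing'') argument of field arithmetic. Write $\overline{E'}$ as an increasing union of smooth finitely generated $G$-stable $\Ebar$-algebras $A_n$, for $n\ge1$. The group $G$ acts diagonally, continuously and semilinearly on $A_n\otimes_{\Ebar,j}\Fbar$. By Galois descent, the invariants form the coordinate ring of a smooth geometrically integral affine $F$-variety $W_n$. The points of $W_n(F)$ are the homomorphisms $h\colon A_n\to\Fbar$ that extend $j$ and commute with $G$. Given an $F$-embedding $\Fbar\to\Fbar_v$, the points of $W_n(F_v)$ have the same description with $\Fbar_v$ and $G_v$.

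Choose finite $G$-stable sets $Z_n\subseteq A_n-\{0\}$ with union $\overline{E'}^\times$. For $k\le n$, the coefficients of the polynomial
\[
\prod_{a\in Z_k}\bigl(U-(a\otimes a^{-1}-1)\bigr)
\]
in $U$ are $G$-invariant, so they are regular functions on $W_n$. At a point $h$, its roots are the elements $h(a)/a-1$. All of these have positive valuation if and only if all non-leading coefficients do. Fix $\pi\in K^\times$ of absolute value less than $1$ at each place in $S$. Let $c^{(n)}$ be the tuple of these non-leading coefficients for all $k\le n$, each divided by $\pi^n$. Put
\[
H_n=\{h\in W_n(F):\text{all entries of }c^{(n)}(h)\text{ lie in }B(F)\}.
\]
Restriction gives definable maps $H_{n+1}\to H_n$, and every element of $\varprojlim H_n$ is an admissible extension of $j$ to $\overline{E'}$.

\begin{lemma}\label{L:elementary}
If $j\colon\Ebar\to\Fbar$ is admissible, then $j|_E$ is a partial elementary map from $F$ to $F$ in the language of $\LL$.
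\end{lemma}

\begin{proof}
Taking $G$-invariants gives $j(E)=j(\Ebar)\cap F$. So $j(E)$ is closed, and $j^{-1}$ is admissible. An element $a\in F$ lies in $R_\pp(F)$ if and only if $|a|_v\le1$ for all sequences $v$ of places above $\pp$. For such $v$ and for $a\in E$, smallness and the ultrametric inequality give $|j(a)|_v=|a|_v$. Thus $j|_E$ is a partial isomorphism.

By the back-and-forth criterion, it remains to extend $j$ admissibly to $\overline{E'}$, where $E'$ is the relative algebraic closure of $E(x)$ for a given $x\in F$. For each $v\in\calS^{\N}$, Lemma~\ref{L:small}(ii) gives a point of $W_n(F_v)$ at which all entries of $c^{(n)}$ have absolute value less than $1$. Write $(W_n,c^{(n)})$ as an ultraproduct of smooth geometrically integral $L$-varieties with tuples of functions. Almost all of these satisfy hypothesis~(i) of Proposition~\ref{P:local-global}, since otherwise places where it fails would form a sequence $v$ with no such point. That proposition, with $r=0$, and \L o\'s's theorem give $H_n\ne\emptyset$. By saturation, $\varprojlim H_n\ne\emptyset$.
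\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:open}]
Let $E'$ be the relative algebraic closure of $E(x)$, and let $j$ be the identity on $\Ebar$. Choose the $A_n$ to contain $\Ebar[x_1^{\pm1},\dots,x_r^{\pm1}]$. This is the coordinate ring of $V_{\Ebar}$, because $E(x)$ is regular over $E$. So the invariant functions $x_i\otimes1$ define a dominant morphism $\phi\colon W_n\to V_F$, with $\phi(h)=h(x)$. The inclusion $A_n\to\Fbar$ is a point of $W_n(F)$ at which $c^{(n)}$ vanishes.

Suppose that for each $n$ there were $h\in H_n$ with $\neg\delta(h(x))$. By saturation there would be an admissible embedding $j'$ of $\overline{E'}$, fixing $E$, with $\neg\delta(j'(x))$. This contradicts Lemma~\ref{L:elementary}. Hence $(W_n,\phi,c^{(n)})$ has the required property for some $n$.
\end{proof}

\section{Divisors}\label{S:divisors}

We regard $\Gamma$ as a structure in the language $\{+,-,0,\le\}$. Let $\overline\Gamma$ be the corresponding structure for $L=\Qbar$.

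\begin{lemma}\label{L:Gamma}
Let $q\in K[z]$ be irreducible, let $h_1,\dots,h_n\in K[z]$, and let $\psi$ be a formula in $n$ variables in the language of $\Gamma$. The truth of
\[
\overline\Gamma\models\psi(\dv h_1(\alpha),\dots,\dv h_n(\alpha))
\]
does not depend on the root $\alpha$ of $q$, and can be decided by an algorithm from $(q,h,\psi)$. If $\alpha\in L$, it is unchanged when $\overline\Gamma$ is replaced by $\Gamma$.
\end{lemma}

\begin{proof}
Independence of $\alpha$ holds because $\Gal(\Qbar/K)$ acts on $\overline\Gamma$ compatibly with $\dv$.

Choose a nonzero $s\in\OO_K$ whose prime divisors are exactly the finite places in $S\cup T$. By finiteness of class numbers, $\dv$ identifies $\overline\Gamma$ with $\Qbar^\times/\Zbar[1/s]^\times$, ordered by divisibility. The ring $\Zbar[1/s]$ consists of the fractions $a/b$, with $a,b\in\Zbar$ and $b\ne0$, such that $s$ lies in the radical of $(b)$. All primes containing $b$ are maximal, so this condition says that $1-sz$ is invertible modulo $b$ for all $z\in\Zbar$. Thus $(\Qbar,\overline\Gamma,\dv)$ is interpretable in $\Zbar$, which is decidable~\cite{vdD}.

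Now let $M=K(\alpha)\subseteq L$, and let $u$ be a place of $M$ above some $\qq\in P$. The places of $L$ above $u$ form an inverse limit of a sequence of finite sets. This space has no isolated point. Indeed, for any number field $M'$ between $M$ and $L$, weak approximation gives $d\in K^\times$ that is a square at each place of $S\cup\{\qq\}$ but not a square in $M'$, and every place of $M'$ above $\qq$ splits in $M'(\sqrt d)\subseteq L$. So the space is a Cantor set.

Therefore $\Gamma$ is the direct sum, over all $u$, of copies of the ordered group of locally constant $\Q$-valued functions on the Cantor set. For $a\in M^\times$, the $u$-component of $\dv a$ is the constant $u(a)$. The same description applies to $\overline\Gamma$, so there is an isomorphism $\Gamma\to\overline\Gamma$ respecting the divisors of elements of $M$.
\end{proof}

\begin{lemma}\label{L:pointwise}
Given a quantifier-free formula $\theta$ in the language of ordered groups, one can compute a formula defining in $\Gamma$ the set of tuples $\gamma$ such that $\theta(\gamma(v))$ holds in $\Q$ for all $v\in X$.
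\end{lemma}

\begin{proof}
Using conjunctive normal form, we may assume that $\theta$ is a disjunction of inequalities $\lambda_i\ge0$ and $\mu_k>0$, where the $\lambda_i$ and $\mu_k$ are linear forms over $\Z$. If there is no $\lambda_i$, the set is empty, since $\gamma(v)=0$ for some $v$. Otherwise put
\[
\alpha=\sup\bigl(0,\inf_i(-\lambda_i(\gamma))\bigr),\qquad\beta=\sup\bigl(0,\mu_1(\gamma),\mu_2(\gamma),\dots\bigr).
\]
The condition says that the support of $\alpha$ is contained in that of $\beta$. This holds if and only if every $\eta\in\Gamma$ with $\inf(\eta,\beta)=0$ satisfies $\inf(\eta,\alpha)=0$. For the ``if'' direction, take $\eta$ to be the characteristic function of $\{v:\alpha(v)>0=\beta(v)\}$.
\end{proof}

Let $\LL^+$ be the two-sorted structure $(\LL,\Gamma,\dv)$. A finite system of equations over $\Z$ in variables $x_1,\dots,x_r$ and parameters $y$ defines a family of closed subsets $V_y\subseteq\G_{\mathrm m}^r$. The theory of algebraically closed nontrivially valued fields eliminates quantifiers in the language with a sort for the value group \cite{HHM}*{Theorem~2.1.1}; the elimination is effective because the theory is recursively axiomatized. Apply it to the formula $(\exists x\in V_y)\;v(x)=z$. The result involves finitely many polynomials $q_i\in\Z[y]$. Once we specify which $q_i(y)$ vanish, it becomes a quantifier-free formula of ordered groups in $z$ and the valuations of the other $q_i(y)$.

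By Lemma~\ref{L:pointwise}, we can therefore compute a formula $\Trop_V(y,\gamma)$ that holds in $\LL^+$ if and only if
\[
\text{for each $v\in X$ there exists $x\in V_y(\Lbar_v)$ with $v(x)=\gamma(v)$.}
\]
It is a Boolean combination of equations $q_i(y)=0$ and of formulas of the language of $\Gamma$ in $\gamma$ and the $\dv q_i(y)$.

\section{A complete set of axioms}\label{S:axioms}

Consider the following sentences in the language of $\LL^+$.
\begin{enumerate}
\item[(A1)] The theory of $\LL$, on the field sort, and $\dv0=0$.
\item[(A2)] For each $(q,h,\psi)$ for which the statement displayed in Lemma~\ref{L:Gamma} is true:
\[
(\forall z)\;\bigl(q(z)=0\to\psi(\dv h_1(z),\dots,\dv h_n(z))\bigr).
\]
\item[(A3)] For each family $V$: if $x\in V_y$, then $\Trop_V(y,\dv x)$.
\item[(A4)] For each family $V$: suppose that $\Trop_V(y,\gamma)$ holds, that $W$ is a smooth geometrically integral affine variety, that $\phi\colon W\to V_y$ is dominant, and that $c\colon W\to\Aff^m$ vanishes at a rational point. Then $W$ has a rational point $w$ with $c(w)\in B^m$ and $\dv\phi(w)=\gamma$.
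\end{enumerate}
In (A4) there is one sentence for each bound on the number of variables, the number and the degrees of the polynomials describing $(W,\phi,c)$. The geometric hypotheses are effectively expressible in terms of the coefficients, by elimination theory~\cite{Seidenberg}. Thus (A2)--(A4) form a recursively enumerable set.

\begin{lemma}\label{L:true}
The structure $\LL^+$ satisfies \textup{(A1)--(A4)}. In \textup{(A4)}, if $\phi_1$ is nonconstant, then $\phi_1(w)$ may be taken outside any given number field.
\end{lemma}

\begin{proof}
Axioms (A1) and (A3) are clear, and (A2) follows from Lemma~\ref{L:Gamma}. For (A4) we apply Proposition~\ref{P:local-global}. The rational zero of $c$ gives hypothesis~(i). For $v\in X$, the set $\{x\in V_y(\Lbar_v):v(x)=\gamma(v)\}$ is nonempty and open. Since $V_y$ is geometrically irreducible and $\Lbar_v$ is algebraically closed, this set is Zariski dense in $V_y$. So it meets $\phi(W(\Lbar_v))$, which gives hypothesis~(ii).
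\end{proof}

Let $(F_1,\Gamma_1)$ and $(F_2,\Gamma_2)$ be $\aleph_1$-saturated models of (A1)--(A4). A \emph{matching} is a pair of maps $f\colon E\to F_2$ and $g\colon\Delta\to\Gamma_2$ such that
\begin{itemize}
\item $E$ is a closed subfield of $F_1$, and $f$ is partial elementary in the language of $\LL$;
\item $\Delta$ is a countable subset of $\Gamma_1$, and $g$ is partial elementary in the language of $\Gamma$;
\item $\dv E\subseteq\Delta$, and $g(\dv a)=\dv f(a)$ for all $a\in E$.
\end{itemize}
Then $f(E)$ is closed in $F_2$, so the inverse of a matching is a matching.

\begin{theorem}\label{T:complete}
Every matching is partial elementary in the language of $\LL^+$. The sentences \textup{(A1)--(A4)} axiomatize the complete theory of $\LL^+$.
\end{theorem}

\begin{proof}
Matchings preserve atomic formulas. It suffices to show that one exists, and that each can be extended to any further element of $F_1$ or $\Gamma_1$.

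Let $E$ be the algebraic closure of $K$ in $F_1$. By (A1) and saturation there is a partial elementary map $f\colon E\to F_2$. Any finite tuple $a$ in $E$ has the form $(h_1(\alpha),\dots,h_n(\alpha))$ with $\alpha\in E$, so by (A2) the tuples $\dv a$ and $\dv f(a)$ satisfy the same formulas. Hence $\dv a\mapsto\dv f(a)$ is well defined and partial elementary, and we have a matching.

Now let $(f,g)$ be any matching. It extends to any element of $\Gamma_1$ by saturation. Given $a\in F_1$, let $E'$ be the relative algebraic closure of $E(a)$, and enumerate $(E')^\times$ as $x_1,x_2,\dots$. Extend $g$ to a partial elementary map $g'$ on $\Delta\cup\dv E'$. We need $x'_1,x'_2,\dots\in F_2$ that realize the image under $f$ of the type of $(x_n)$ over $E$ in the language of $\LL$, and that satisfy $\dv x'_n=g'(\dv x_n)$ for all $n$.

By saturation it is enough to treat a finite part of these conditions. So let $x=(x_1,\dots,x_r)$ satisfy a formula $\delta$ over $E$ in the language of $\LL$, and let $\gamma=g'(\dv x)$. We seek $x'\in(F_2^\times)^r$ satisfying $f(\delta)$ with $\dv x'=\gamma$.

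Write the locus of $x$ over $E$ as $V_y$, with $y$ a tuple from $E$. By (A3), we have $\Trop_V(y,\dv x)$. The form of $\Trop_V$ described in Section~\ref{S:divisors} then gives $\Trop_V(f(y),\gamma)$. By saturation, some tuple in $F_2$ satisfies $f(\delta)$ and has locus $V_{f(y)}$ over $f(E)$. Apply Proposition~\ref{P:open} to this tuple to obtain $(W,\phi,c)$. By (A4) there is $w\in W(F_2)$ with $c(w)\in B(F_2)^m$ and $\dv\phi(w)=\gamma$. Then $x'=\phi(w)$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:reduction}]
By Theorem~\ref{T:complete}, with an oracle for the theory of $\LL$ we can decide any sentence about $\LL^+$ by searching for a proof of it or of its negation. The ring
\[
\OO_{L,T}=\{x\in L:\dv x\ge0\text{ and }x\in R_\pp\text{ for all }\pp\in S-T\}
\]
is definable in $\LL^+$. This proves the first statement.

If $\pp\in S-T$, then
\[
R_\pp=\{a/(1+b):a\in\OO_{L,T},\ b\in\pp\OO_{L,T}\},
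\]
since the denominator ideal of an element of $R_\pp$ is coprime to $\pp$. So if $S\cap T$ contains no finite place, then $\LL$ is interpretable in $\OO_{L,T}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:undefinable}]
Let $D\subseteq L$ be an infinite set definable in $\LL^+$ with parameters. In an $\aleph_1$-saturated elementary extension, with field sort $F$, choose $x_1\in D(F)-L$. Let $x_1,x_2,\dots$ enumerate the nonzero elements of the relative algebraic closure of $L(x_1)$ in $F$. Suppose that $(x'_n)$ has the same type as $(x_n)$ over $L$ in the language of $\LL$, and that $(\dv x'_n)$ has the same type as $(\dv x_n)$ over $\Gamma$ in the language of $\Gamma$. Then $x_n\mapsto x'_n$ is part of a matching that fixes $L$ and $\Gamma$, so $x'_1\in D(F)$ by Theorem~\ref{T:complete}.

By saturation, there are a finite tuple $x=(x_1,\dots,x_r)$ and formulas $\delta$ over $L$ and $\psi$ over $\Gamma$, in these two languages, such that $\delta(x)\wedge\psi(\dv x)$ holds, and such that for all $x'\in(F^\times)^r$,
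\[
\delta(x')\wedge\psi(\dv x')\implies x'_1\in D(F).
\]
Let $V_y$ be the locus of $x$ over $L$; its first coordinate is nonconstant. Proposition~\ref{P:open} gives a triple $(W,\phi,c)$ over $F$ for $V_y$ and $\delta$, and $\gamma=\dv x$ satisfies $\psi(\gamma)\wedge\Trop_V(y,\gamma)$. The extension is elementary, so a triple and a tuple $\gamma$ with these properties exist already in $\LL^+$. Lemma~\ref{L:true} now produces an element $\phi_1(w)$ of $D$ outside any given number field.
\end{proof}

\section{Quaternion algebras}\label{S:quaternion}

For a quaternion algebra $H$ over a field, let $\Theta(H)$ be the set of sums of two reduced traces of elements of $H$ of reduced norm $1$. The following lemma goes back to Poonen~\cite{Poonen}*{\S2}, who proved a version over $\Q$. We use the form due to J.~Park.

\begin{lemma}[{\cite{Park}*{Proposition~2.3}}]\label{L:traces}
Let $H$ be a quaternion algebra over a number field $M$, unramified at the archimedean places. Then $\Theta(H)$ is the set of elements of $M$ that are integral at all places where $H$ ramifies.
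\end{lemma}

\begin{lemma}\label{L:R_p}
If $L=K^S$, then each $R_\pp$ is existentially definable in the field $L$ with parameters from $K$.
\end{lemma}

\begin{proof}
Choose a finite place $\qq\notin S$, and let $H$ be the quaternion algebra over $K$ ramified exactly at $\pp$ and $\qq$. By weak approximation, $K^S$ contains a quadratic extension $K_1$ of $K$ in which $\qq$ does not split. Let $M$ be a number field with $K_1\subseteq M\subseteq K^S$. The local degrees of $M/K$ are even above $\qq$ and equal to $1$ above $\pp$, so $H\otimes_KM$ ramifies exactly at the places above $\pp$. By Lemma~\ref{L:traces}, $\Theta(H\otimes_KM)=R_\pp\cap M$. Taking the union over all $M$ gives $\Theta(H\otimes_KL)=R_\pp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:decidable}]
Let $L=K^S$. A.~Fehm~\cite{Fehm}, extending \cite{FHV} and \cite{Ershov1996}, proved that the field $K^S$ is decidable for every number field $K$ and every finite set $S$ of places. By Lemma~\ref{L:R_p}, the structure $\LL$ is decidable too. By Theorem~\ref{T:reduction}, so is $\OO_{K^S,T}$.

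For $K=\Q$, the choice $S=\{p\}$ and $T=\{\infty\}$ gives $\Z^{\mathrm{t}p}$, and the choice $S=\{\infty\}$ and $T=\{\infty,p\}$ gives $\Z^{\mathrm{tr}}[1/p]$.
\end{proof}

\end{document}
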